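\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
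\numberwithin{equation}{section}

\begin{document}

\title[Sharp-Interface Limit of Critical Points]{The Sharp-Interface Limit of Critical Points\\ of the Planar Phase-Field Model of Fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical points of the planar Ambrosio--Tortorelli functional as the regularization length tends to zero. Assuming only that energies and displacements are bounded, we prove that the phase-field energy is asymptotically equipartitioned and concentrates on a closed rectifiable crack with integer multiplicity. The limit is stationary for the Mumford--Shah energy, with length counted with this multiplicity. In particular, at a regular crack tip the energy release rate is an integer multiple of the toughness. Beyond dimension one, stationarity of the limit was known only under an assumption of convergence of energies. The main new tool is a rigidity theorem for cracks that border a stress-free region.
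\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the sharp-interface limit of those states of the phase-field model of brittle fracture that can actually be computed, namely its critical points. For a bounded open set $\Om\subset\R^2$, the model of Bourdin, Francfort, and Marigo~\cite{BFM} is based on the Ambrosio--Tortorelli functional
\begin{equation}\label{AT}
\J_\eps(u,v):=\int_\Om(\eta+v^2)|\nabla u|^2\di z+\int_\Om\Big(\eps|\nabla v|^2+\frac{(1-v)^2}{4\eps}\Big)\di z .
\end{equation}
Here $u$ is the antiplanar displacement, $v\in[0,1]$ is the phase field, $0<\eta\ll\eps$, and units are chosen so that the toughness is one. By~\cite{AT}, the $\Gamma$-limit of $\J_\eps$ as $\eps\to0$ is the Mumford--Shah energy
\begin{equation}\label{MS}
\G(u):=\int_\Om|\nabla u|^2\di z+\HH^1(J_u),
\end{equation}
where $J_u$ is the jump set of $u$. This gives convergence of global minimizers, and Giacomini~\cite{G} proved convergence of evolutions of global minimizers.

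Since $\J_\eps$ is not convex, the alternate minimization used in simulations is only known to produce critical points~\cite{B}. For fixed $\eps$, the consistency of such schemes is well developed. Knees and Negri~\cite{KN} let the time step tend to zero, and Almi and Belz~\cite{AB} proved that finite element evolutions of critical points converge as the mesh is refined. To relate computed states to Griffith's theory, one has also to let $\eps\to0$. Here $\Gamma$-convergence gives no equation for the limit.

In dimension one, limits of critical points were described by Francfort, Le, and Serfaty~\cite{FLS}; see also~\cite{BMR1,Le,R}. In higher dimensions, Babadjian, Millot, and Rodiac~\cite{BMR} proved that the limit $u$ is stationary for $\G$ under inner variations, \emph{provided that} the energies converge to the Mumford--Shah energy of~$u$. In the plane, Babadjian, Rakovsky, and Rodiac~\cite{BRR} recently weakened this hypothesis to convergence of the second integral in~\eqref{AT} to the length of the jump set. Both hypotheses prescribe the limit of the surface energy in advance, and neither follows from criticality. For the scalar Allen--Cahn equation, Hutchinson and Tonegawa~\cite{HT} showed that no such hypothesis is needed if interfaces are counted with integer multiplicity.

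We prove the corresponding result for~\eqref{AT}. For every sequence of critical points with bounded energy and bounded displacement, the following facts hold along a subsequence (see Theorem~\ref{main}):
\begin{enumerate}
\item \emph{Concentration}: the damaged zones converge to a closed rectifiable set $K$ of finite length, and the displacements converge strongly outside $K$;
\item \emph{Quantization}: the two parts of the phase-field energy are asymptotically equal, and their sum converges to $\theta\HH^1\res K$ with $\theta$ a positive integer function;
\item \emph{Stationarity}: the limit is stationary for $\int_\Om|\nabla u|^2\di z+\int_K\theta\di\HH^1$.
\end{enumerate}
Every integer multiplicity occurs (Proposition~\ref{example}). Integrality is what gives (3) its mechanical content, since an arbitrary density $\theta$ would amount to an arbitrary, variable toughness. With it, we obtain Griffith's equality at regular crack tips, up to the integer $\theta$ (Corollary~\ref{griffith}).

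The proof in~\cite{HT} rests on a sign for the discrepancy between gradient and potential energy, and on the resulting monotonicity formula. In~\eqref{AT} the elastic energy enters the discrepancy with the wrong sign, and it may be trapped between nearby cracks. A similar loss of sign occurs for Allen--Cahn systems, for which Bethuel~\cite{Be} proved rectifiability of the limit interface in the plane. Like him, we use the Pohozaev identity on well-chosen circles, and we regard the potential energy as the basic measure.

We write the stress-energy tensor in terms of an Airy function $\Phi$. This function is subharmonic, and its Laplacian is twice the potential energy. For Mumford--Shah minimizers, the same structure is expressed by L\'eger's formula~\cite{L}. The rank-one structure of the singular part of the limit tensor was used in~\cite{BRR}.

The main new point is Theorem~\ref{rigid}. It says that a stress-free region bordered by a limit crack is locally convex, and that an entire limit with linear growth and a stress-free half-plane consists of parallel unloaded cracks. No regularity of the crack is assumed. The two statements are proved together, by a continuous induction on the multiplicity. We then magnify a typical point of the crack, chosen by means of maximal functions as in~\cite{Lin}. Either the crack splits into parallel cracks of smaller multiplicity, or it stays flat down to scale $\eps$, where we show that it is the one-dimensional profile.

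Let us also say what is not proved. Our results are interior ones, whereas~\cite{BMR,BRR} also treat variations up to a Dirichlet boundary. We do not exclude concentration of elastic energy on $K$, although we show that it leaves no trace in the limit equation. The weak Neumann condition on an irregular crack, left open in~\cite{BMR,BRR}, remains open; on regular arcs we obtain it except on straight segments of constant opening. Finally, we deal with unconstrained critical points. Under the one-sided stability condition of~\cite{AB} alone, quantization is false (Section~\ref{examples}).

\subsection*{Plan of the paper}
Section~\ref{setting} contains the definitions and the statements. In Section~\ref{clearing} we prove a clearing-out estimate in terms of the Airy function, and in Section~\ref{rigidity} the rigidity theorem. Theorem~\ref{main} is proved in Section~\ref{limit}. Section~\ref{examples} gives two examples, and two auxiliary lemmas are proved in the appendix.

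\section{Setting of the problem}\label{setting}

Points of the plane are written $z=(x,y)$. We set $\Hp:=\{y>0\}$ and $y^+:=\max\{y,0\}$, and $B_r(z)$ is an open disc, with $B_r:=B_r(0)$. We say that sets $D_k$ \emph{converge} to a relatively closed set $K$ in $U$ if every point of $K$ is a limit of points of $D_k$ and every compact subset of $U\setminus K$ misses $D_k$ for large $k$.

\subsection*{Phase-field setting}
Throughout the paper we abbreviate
\[
p:=1-v,\qquad a:=\eta+v^2,\qquad \mu:=\eps|\nabla v|^2+\frac{p^2}{4\eps},\qquad m:=\frac{p^2}{2\eps},
\]
and $E(U):=\int_U(a|\nabla u|^2+\mu)\di z$. Along a sequence, these quantities carry its index.

\begin{definition}
Let $\eps,\eta>0$. A \emph{critical point} in an open set $U$ is a smooth pair $(u,v)$ with $0\le v\le1$ and
\begin{equation}\label{EL}
\dive(a\nabla u)=0,\qquad \eps\Delta v=v|\nabla u|^2-\frac{p}{4\eps}\qquad\text{in }U.
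\end{equation}
\end{definition}

Smoothness is no restriction, because weak $H^1$ solutions with $0\le v\le1$ are smooth in the interior~\cite[Section~3.1]{BMR}. No boundary condition is imposed.

\subsection*{Sharp-interface setting}
For $\xi\in\R^2$ let $Q(\xi):=2\xi\otimes\xi-|\xi|^2I$. The approximate unit tangent and normal of a rectifiable set are denoted by $\tau$ and $\nu$. We refer to~\cite{AFP} for $BV$ and $SBV$ functions.

\begin{definition}\label{stationary}
A \emph{stationary configuration} in $\Om$ is a triple $(u,K,\theta)$ such that:
\begin{enumerate}
\item $K\subset\Om$ is relatively closed and countably $\HH^1$-rectifiable, and $\theta\colon K\to\{1,2,\dots\}$ is $\HH^1$-integrable;
\item $u\in SBV(\Om)\cap L^\infty(\Om)$ is harmonic in $\Om\setminus K$, and its approximate gradient satisfies $\nabla u\in L^2(\Om;\R^2)$ and $\dive\nabla u=0$ in $\Om$;
\item for every $X\in C^1_c(\Om;\R^2)$,
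\begin{equation}\label{inner}
\int_\Om\big(|\nabla u|^2I-2\nabla u\otimes\nabla u\big):DX\di z+\int_K\theta\,\tau\otimes\tau:DX\di\HH^1=0 .
\end{equation}
\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $(u_k,v_k)$ be critical points in $\Om$ with parameters $\eps_k\to0$ and $\eta_k/\eps_k\to0$. Assume that
\[
\sup_k\big(\J_{\eps_k}(u_k,v_k)+\|u_k\|_\infty\big)<\infty .
\]
Then there is a stationary configuration $(u,K,\theta)$ such that, along a subsequence:
\begin{enumerate}
\item $u_k\to u$ in $L^2(\Om)$ and in $H^1_\loc(\Om\setminus K)$, $v_k\to1$ locally uniformly in $\Om\setminus K$, and the sets $\{v_k\le\frac12\}$ converge to $K$;
\item $\eps_k|\nabla v_k|^2-\dfrac{(1-v_k)^2}{4\eps_k}\to0$ in $L^1_\loc(\Om)$;
\item in the sense of Radon measures in $\Om$,
\[
\mu_k\rightharpoonup\theta\,\HH^1\res K,\qquad 2\eps_k\nabla v_k\otimes\nabla v_k\rightharpoonup\theta\,\nu\otimes\nu\,\HH^1\res K,\qquad a_kQ(\nabla u_k)\rightharpoonup Q(\nabla u).
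\]
\end{enumerate}
\end{theorem}

\begin{remark}
For bounded Dirichlet data, the bound on $u_k$ follows from the maximum principle. Under the hypotheses of~\cite{BMR} or~\cite{BRR} one has $\theta\HH^1\res K=\HH^1\res J_u$, and~\eqref{inner} is the interior part of their conclusion. If irreversibility is imposed by setting $v=0$ on a given closed set, as in~\cite{B}, the theorem applies outside that set.
\end{remark}

Where the crack is regular, we recover pointwise laws. We write $\partial_\tau\tau=\kappa\nu$ and $[f]:=f^+-f^-$, where $+$ is the side into which $\nu$ points.

\begin{corollary}\label{griffith}
In Theorem~\ref{main}, let $\Sigma\subset K$ be a $C^2$ arc without endpoints, relatively open in $K$, such that $\nabla u$ is continuous up to $\Sigma$ from each side. Then $\theta$ is constant on $\Sigma$, and
\begin{equation}\label{laws}
\theta\kappa+[|\nabla u|^2]=0,\qquad \partial_\nu u\;\partial_\tau[u]=0\qquad\text{on }\Sigma .
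\end{equation}
In particular, $\partial_\nu u=0$ on $\Sigma$ outside a union of straight segments on each of which $[u]$ is constant.

Suppose moreover that $z_0$ is an endpoint of $\Sigma$, that $\overline B_r(z_0)\subset\Om$ meets $K$ only in $\Sigma\cup\{z_0\}$, and that $\partial B_r(z_0)$ crosses $\Sigma$ once, transversally. If $\tau$ is the tangent at the crossing, oriented towards $z_0$, and $n$ is the outer normal of the disc, then
\begin{equation}\label{Jint}
\int_{\partial B_r(z_0)}\big(|\nabla u|^2n-2\,\partial_nu\,\nabla u\big)\di\HH^1=\theta\,\tau .
\end{equation}
Thus the energy release rate at the tip equals the positive integer $\theta$.
\end{corollary}

\subsection*{The Airy function}
Let $(u,v)$ be a critical point in a convex open set $U$. By~\eqref{EL}, the symmetric tensor
\[
T:=\frac{p^2}{4\eps}I-aQ(\nabla u)-\eps Q(\nabla v)
\]
is divergence free, and its trace is $m$. Hence there are a function $\Phi$, unique up to affine functions, and a function $w$, unique up to constants, such that
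\begin{equation}\label{airy}
D^2\Phi=mI-T=\frac{p^2}{4\eps}I+aQ(\nabla u)+\eps Q(\nabla v),\qquad \Delta\Phi=m,\qquad\nabla^\perp w=a\nabla u .
\end{equation}
To \emph{rescale} by $r$ around $z_0$ means to replace $(u,v,w,\Phi,\eps)$ by
\[
\big(r^{-1/2}u(z_0+r\,\cdot),\ v(z_0+r\,\cdot),\ r^{-1/2}w(z_0+r\,\cdot),\ r^{-1}\Phi(z_0+r\,\cdot),\ \eps/r\big).
\]
This preserves~\eqref{EL} and~\eqref{airy} and divides the energy by $r$. It does not change $\eta$, integrals of the energy densities along lines, or the number
\[
\lambda:=\sqrt{\eta/\eps}\;\osc_Uu .
\]

\begin{definition}
Let $U$ be convex and open. An \emph{admissible sequence} in $U$ is a sequence of critical points with $\eps_k,\eta_k,\lambda_k\to0$, defined in convex open sets which eventually contain each compact subset of $U$. We denote by $\CC(U)$ the class of $L^1_\loc(U)$ limits of Airy functions of admissible sequences. Each $\Phi\in\CC(U)$ is subharmonic, and is identified with its upper semicontinuous representative. Its \emph{crack} is $K(\Phi):=\supp\Delta\Phi$.
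\end{definition}

The class $\CC$ is stable under rescalings, rigid motions, addition of affine functions and, by a diagonal argument, $L^1_\loc$ limits. No energy bound is required in its definition. This is essential, since we shall blow up at points where the energy density is not controlled.

\begin{theorem}\label{rigid}
There is a constant $c_0>0$ such that the following holds.
\begin{enumerate}
\item If $\Phi\in\CC(B_r)$ vanishes in $B_r\cap\{y<cx^2\}$ for some $c>0$, then $0\notin K(\Phi)$.
\item If $\Phi\in\CC(\R^2)$ vanishes in $\{y<0\}$ and $\Phi(z)\le C(1+|z|)$, then $\Phi$ is a finite sum $\sum_i\theta_i(y-y_i)^+$ with distinct $y_i$ and $\theta_i\ge c_0$.
\end{enumerate}
\end{theorem}

\section{The clearing-out estimate}\label{clearing}

We begin with a pointwise bound, which is proved in the appendix.

\begin{lemma}\label{pointwise}
Let $(u,v)$ be a critical point in $B_{8\eps}(z)$ with $\eta,\lambda\le1$. Then $\eps|\nabla v|+\eps a|\nabla u|^2\le Cp$ at $z$, with $C$ universal. In particular, at $z$,
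\begin{equation}\label{pw}
\mu\le Cm,\qquad a|\nabla u|^2+\mu\le Cp/\eps .
\end{equation}
\end{lemma}

The second equation in~\eqref{EL} gives the identities
\begin{equation}\label{ident}
\mu=pv|\nabla u|^2+\frac\eps2\Delta p^2,\qquad \frac p{4\eps}=v^2|\nabla u|^2+\mu+\frac\eps2\Delta(1-v^2).
\end{equation}
Consider a critical point in $B_1$ with $\eps\le1$. Testing the second identity with a cut-off function, and using $\eps p\le p^2/(4\eps)+\eps^3$, we get
\begin{equation}\label{pint}
\int_{B_{3/4}}\frac p\eps\di z\le C\big(E(B_1)+\eps^3\big).
\end{equation}
Since $p^2+|\nabla p^2|\le6\mu$, we also have
\begin{equation}\label{circles}
\int_{1/2}^\rho\max_{\partial B_t}p^2\di t\le C\int_{B_\rho}\mu\di z\qquad\text{for }\tfrac12<\rho\le1 .
\end{equation}

The next lemma says that a small phase-field energy is negligible with respect to the total energy.

\begin{lemma}\label{harm}
Consider an admissible sequence defined in $B_1$ with $\int_{B_1}\mu_k\to0$, and let $e_k$ be numbers with $E_k(B_1)+\eps_k^3\le e_k<\infty$. Along a subsequence, $\sqrt{a_k/e_k}\,\nabla u_k\to\nabla h$ in $L^2(B_{2/3})$ for a harmonic function $h$, and $e_k^{-1}\int_{B_{1/2}}\mu_k\to0$.
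\end{lemma}

\begin{proof}
By~\eqref{circles} and Fatou's lemma there are $\rho\in(\frac23,\frac34)$, constants $c_k$ and a subsequence such that $p_k\to0$ uniformly on $\partial B_\rho$ and $\tilde u_k:=(u_k-c_k)/\sqrt{e_k}$ converges weakly in $H^1(\partial B_\rho)$. The harmonic extensions of these traces converge in $H^1(B_\rho)$ to some $h$. As $u_k$ minimizes $\int_{B_\rho}a_k|\nabla\cdot|^2$ for its boundary values, and $a_k\le1+\eta_k$,
\begin{equation}\label{upper}
\limsup_k\int_{B_\rho}a_k|\nabla\tilde u_k|^2\le\int_{B_\rho}|\nabla h|^2 .
\end{equation}
Let $\xi$ be a weak $L^2$ limit of $\sqrt{a_k}\nabla\tilde u_k$. The functions $\tilde u_k$ are uniformly bounded in $B_\rho$ by the maximum principle, and $\nabla p_k^2\to0$ in $L^1$. Moreover $(1-p_k^2)/\sqrt{a_k}$ is bounded by $2$ and tends to $1$ in measure. Hence, along a subsequence, $(1-p_k^2)\tilde u_k$ converges weakly in $W^{1,1}(B_\rho)$ to a function with gradient $\xi$ and the same trace as $h$. By~\eqref{upper} and Dirichlet's principle, $\xi=\nabla h$ and the convergence to $\xi$ is strong in $L^2$.

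By~\eqref{circles} there are $s_k\to0$ and sets $A_k\subset(\frac12,\frac23)$ of measure at least $\frac1{12}$ such that $p_k\le s_k$ on $\partial B_t$ for $t\in A_k$. Since $T_k$ and $Q(\nabla h)$ are divergence free, we have the Pohozaev identities
\[
\int_{B_t}m_k=t\int_{\partial B_t}T_kn\cdot n,\qquad\int_{\partial B_t}Q(\nabla h)n\cdot n=0 .
\]
Integrating over $t\in A_k$ and using $\mu_k\le Cp_k^2/\eps_k$, we find
\[
\frac1{e_k}\int_{B_{1/2}}m_k\le C\int_{B_{2/3}}|a_kQ(\nabla\tilde u_k)-Q(\nabla h)|+\frac{Cs_k}{e_k}\int_{B_{2/3}}\frac{p_k}{\eps_k}.
\]
The right-hand side tends to zero by~\eqref{pint}, and we conclude by~\eqref{pw}.
\end{proof}

For a disc $B$, let $N(\Phi;B):=\inf_\ell\fint_B|\Phi-\ell|$, the infimum being over affine functions.

\begin{proposition}\label{clear}
There is $\delta_0>0$ with the following property. Consider an admissible sequence defined in $B_1$, and let $N:=\limsup_kN(\Phi_k;B_1)$. Then
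\[
\limsup_k\|\nabla w_k\|_{L^{3/2}(B_{1/2})}\le C\sqrt N .
\]
If $N\le\delta_0$, then $E_k(B_{3/4})$ is bounded, $v_k\to1$ uniformly in $B_{1/2}$, and $\int_{B_{1/2}}\mu_k\to0$.
\end{proposition}

\begin{proof}
Let $N_k:=N(\Phi_k;B_1)$. From $\Delta\Phi_k=m_k\ge0$ and~\eqref{pw} we get $\int_{B_{7/8}}\mu_k\le CN_k$. The weak $L^1$ Calder\'on--Zygmund estimate then gives $\|D^2\Phi_k\|_{L^{3/4}(B_{5/6})}\le CN_k$. Since $a_k|\nabla u_k|^2\le|D^2\Phi_k|+C\mu_k$, it follows that
\[
\|\sqrt{a_k}\nabla u_k\|_{L^{3/2}(B_{5/6})}\le C\sqrt{N_k}.
\]
This proves the first claim. If $N_k$ is small, this bound and~\eqref{circles} give $t\in(\frac34,\frac56)$ with $v_k\ge\frac12$ on $\partial B_t$ and $\int_{\partial B_t}|\nabla u_k|\le C\sqrt{N_k}$. If $c$ is a value of $u_k$ on this circle, then
\[
\int_{B_t}a_k|\nabla u_k|^2=\int_{\partial B_t}(u_k-c)\,a_k\partial_nu_k\le CN_k .
\]
So $E_k(B_{3/4})\le CN_k$.

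Next, there is $\delta_1\in(0,1)$ such that every critical point in $B_1$ with $\eps,\eta,\lambda,E(B_1)\le\delta_1$ satisfies
\begin{equation}\label{decay}
16E(B_{1/16})\le\tfrac12\big(E(B_1)+\eps^3\big).
\end{equation}
Otherwise we apply Lemma~\ref{harm} to a sequence of counterexamples, with $e_k=E_k(B_1)+\eps_k^3$. As $|\nabla h|^2$ is subharmonic, we get $\frac12\le16\int_{B_{1/16}}|\nabla h|^2\le\frac14$, which is absurd.

Let $z\in B_{1/2}$, $r_j:=16^{-j}/4$ and $\omega_j:=E_k(B_{r_j}(z))/r_j$. If $\delta_0$ is small and $k$ is large, then $\omega_0\le\delta_1$. As long as $\eps_k/r_j\le\delta_1$, iteration of~\eqref{decay} gives $\omega_j\le\delta_1$ and $\omega_j\le2^{-j}+(\eps_k/r_j)^3$. Fix $L\ge1/\delta_1$ and stop when $r_j\in[L\eps_k,16L\eps_k]$. Since $|\nabla p_k|\le Cp_k/\eps_k$ by Lemma~\ref{pointwise},
\[
p_k(z)^2\le C\eps_k^{-1}E_k(B_{\eps_k}(z))\le CL\,(2^{-j}+L^{-3}).
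\]
Letting $k\to\infty$ and then $L\to\infty$ shows that $p_k\to0$ uniformly in $B_{1/2}$. The last claim follows from $\mu_k\le Cp_k^2/\eps_k$ and~\eqref{pint}, rescaled to $B_{3/4}$.
\end{proof}

We collect the consequences for the class $\CC$.

\begin{proposition}\label{class}
Let $\Phi\in\CC(U)$ be the limit of $\Phi_k$, let $K:=K(\Phi)$, and let $B_r(z)\Subset U$.
\begin{enumerate}
\item[(a)] Along a subsequence and up to constants, $w_k\rightharpoonup w$ in $W^{1,3/2}_\loc(U)$, and
\begin{equation}\label{wbound}
\Big(\fint_{B_{r/2}(z)}|\nabla w|^{3/2}\Big)^{2/3}\le\frac Cr\,N(\Phi;B_r(z))^{1/2}.
\end{equation}
Locally in $U\setminus K$, we have $v_k\to1$ uniformly, $\nabla u_k\to\nabla^\perp w$ in $L^2$, and $\Phi_k\to\Phi$ in $W^{2,1}$. In $U\setminus K$ the function $w$ is harmonic and
\begin{equation}\label{hopf}
D^2\Phi=-Q(\nabla w),\qquad\text{so that}\quad\partial_{xx}\Phi=(\partial_yw)^2-(\partial_xw)^2 .
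\end{equation}
\item[(b)] If $N(\Phi;B_r(z))\le\delta_0r$, then $K\cap B_{r/2}(z)=\emptyset$.
\item[(c)] If $\Phi^j\in\CC$ converge to $\Phi$ in $L^1_\loc(U)$, then $K(\Phi^j)$ converges to $K$.
\item[(d)] If $z\in K$ and $N(\Phi;B_r(z))\le Ar$, then $\Delta\Phi(B_r(z))\ge c(A)\,r$, with $c(A)>0$.
\item[(e)] If the energies are locally bounded and $0<s\le\frac12$, then $\{p_k\ge s\}$ converges to $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (b) and~\eqref{wbound} are Proposition~\ref{clear}, rescaled. Near a point outside $K$ the function $\Phi$ is harmonic, so $N(\Phi;B_r)=O(r^2)$ on discs centered there. Proposition~\ref{clear} and Lemma~\ref{harm}, with $e_k$ constant, then give the rest of (a). The same remark, together with (b) and $\Delta\Phi^j\rightharpoonup\Delta\Phi$, gives (c). If (d) failed, rescaled counterexamples would converge, up to affine functions and a subsequence, to a harmonic function. This contradicts (c).

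For (e) it remains to show that a disc in which $v_k\ge\frac12$ along a subsequence misses $K$. In such a disc we may assume $u_k-c_k\rightharpoonup u$ in $H^1$. Since $a_k\to1$ in measure, $u$ is harmonic. For a test function $\varphi$,
\[
\int\varphi\,a_k|\nabla u_k|^2=-\int(u_k-c_k)\,a_k\nabla u_k\cdot\nabla\varphi\to\int\varphi|\nabla u|^2 .
\]
So $|\nabla u_k|^2$ is locally equi-integrable, and the first identity in~\eqref{ident} gives $\mu_k\rightharpoonup0$.
\end{proof}

From now on we fix $c_0>0$ such that $c_0\fint_{B_1}y^+<\delta_0$. By (b), if the rescalings of $\Phi$ around a point of $K(\Phi)$ converge to $\alpha y^+$ up to affine functions, then $\alpha\ge c_0$.

\section{Rigidity of cracks bordering a stress-free region}\label{rigidity}

This section contains the proof of Theorem~\ref{rigid}. We use two classical facts. Subharmonic functions that are locally uniformly bounded above and vanish on a fixed disc form a precompact family in $L^1_\loc$~\cite[Theorem~3.2.12]{H}. The value of a subharmonic function at a point is its upper limit along any segment ending there~\cite[Theorem~3.8.3]{Ra}.

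If $\Phi$ is subharmonic near $(x_0,0)$ and vanishes there for $y<0$, we define its \emph{multiplicity} by
\[
\alpha(x_0):=\limsup_{\Hp\ni z\to(x_0,0)}\Phi(z)/y .
\]
The next lemma is standard potential theory, and a proof is included in the appendix.

\begin{lemma}\label{potential}
Let $\Phi$ be subharmonic near $\overline B_\rho$ and vanish for $y<0$. In $B_\rho\cap\Hp$,
\begin{equation}\label{riesz}
\Phi(z)=f(z)-\int_{B_\rho\cap\Hp}G(z,\zeta)\di\Delta\Phi(\zeta),\qquad G(z,\zeta):=\frac1{2\pi}\log\frac{|z-\bar\zeta|}{|z-\zeta|},
\end{equation}
with $f$ harmonic in $B_\rho$ and odd in $y$. Moreover $0\le\alpha(0)<\infty$,
\begin{equation}\label{carleman}
\int_{B_r\cap\Hp}y\,\big(\Phi-\alpha(0)y\big)\di z\ge0\qquad\text{for }0<r<\rho,
\end{equation}
and $r^{-1}\Phi(r\,\cdot)\to\alpha(0)y^+$ in $L^1_\loc(\R^2)$ as $r\to0$.
\end{lemma}

Points of almost minimal multiplicity are regular.

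\begin{lemma}\label{regular}
There is $c_1>0$ with the following property. Let $\Phi$ be of class $\CC$ near $(x_0,0)$ and vanish for $y<0$. If $\alpha(x)\ge\alpha(x_0)-c_1$ for $x$ near $x_0$, then $\Phi=\alpha(x_0)y^+$ near $(x_0,0)$.
\end{lemma}

\begin{proof}
The function $\Psi:=(\alpha(x_0)+c_1)y-\Phi$ is nonnegative in $\Hp$ near $(x_0,0)$. For $x$ near $x_0$ and small $t>0$, \eqref{carleman} gives $\int_{B_{2t}(x,0)\cap\Hp}y\Psi\le Cc_1t^4$. Hence $N(\Phi;B_{t/2}(x,t))\le Cc_1t$, and $(x,t)\notin K(\Phi)$ if $c_1$ is small.

So $\Phi$ and $w$ are harmonic in an upper half-disc. By~\eqref{hopf} we may assume $w=0$ for $y<0$. Both functions are in $W^{1,1}$ across $\{y=0\}$, so they have zero trace and extend harmonically by odd reflection. On $\{y=0\}$, \eqref{hopf} now gives $\partial_yw=0$. Thus $w=0$, and $\Phi$ is affine in the half-disc.
\end{proof}

For $A>0$ we consider the following two statements.
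\begin{enumerate}
\item[$(T_A)$] If $\Phi\in\CC(B_r)$ vanishes in $\{y<cx^2\}$ for some $c>0$, and $\alpha(0)\le A$, then $0\notin K(\Phi)$.
\item[$(H_A)$] If $\Phi\in\CC(\R^2)$ vanishes in $\{y<0\}$ and $\Phi\le Ay^+$, then $\Phi$ depends only on $y$.
\end{enumerate}
Statement $(T_A)$ holds for $A<c_0$. If a function of class $\CC$ depends only on $y$, then it is convex, and its derivative jumps by at least $c_0$ at each point of the support of its second derivative. So in $(H_A)$ the function $\Phi$ is a finite sum as in Theorem~\ref{rigid}(2).

\begin{proposition}\label{HtoT}
If $(H_A)$ holds, then $(T_{A'})$ holds for some $A'>A$.
\end{proposition}

\begin{proof}
Suppose that $\Phi^j$ is a counterexample to $(T_{A+1/j})$ for every $j$. Let $w^j$ be given by Proposition~\ref{class}(a), with $w^j=0$ for $y<0$.

\emph{Step 1: choice of the scale.} Set
\[
h_j(r):=\frac1r\min_{\beta\in\R}\fint_{B_r}|\Phi^j-\beta y^+| .
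\]
As $r\to0$ we have $h_j(r)\to0$, and the optimal $\beta$ tends to the multiplicity, which is at least $c_0$. Since $\Phi^j$ vanishes below a parabola, $h_j(r)/r^2$ is bounded away from zero. Hence there are arbitrarily small dyadic radii $r$ at which $h_j(r)/r^3$ is at least as large as at all larger dyadic radii in a fixed interval $(0,\bar r_j]$. If $r$ has this property and $h_j(r/2)\ge h_j(r)$, then $r/2$ has it too. As $h_j(r)\to0$, there are arbitrarily small such radii with $h_j(r/2)<h_j(r)$.

We rescale by one of them, taken small enough. With $h_j:=h_j(1)$ we then have $0<h_j\to0$, $\Phi^j\le(A+2/j)y^+$ in $B_{2^j}$, and
\begin{equation}\label{doubling}
h_j(2^i)\le8^ih_j\quad\text{for }0\le i\le j,\qquad h_j(\tfrac12)<h_j .
\end{equation}
Let $\beta_j$ be optimal for $h_j(1)$, and put
\[
\tilde\Phi^j:=(\Phi^j-\beta_jy^+)/h_j,\qquad\tilde w^j:=w^j/\sqrt{h_j}.
\]
Below, $R\ge1$ is arbitrary, $j$ is large, and constants may depend on $R$ and $A$.

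\emph{Step 2: compactness.} By~\eqref{doubling}, $\tilde\Phi^j$ is bounded in $L^1_\loc(\R^2)$. Testing the Laplacian of its odd extension with $y$ times a radial cut-off, we get
\begin{equation}\label{moment}
\int_{B_R}y^+\di\Delta\Phi^j\le Ch_j .
\end{equation}
We have $G\ge0$ and $\int_\R G((x,y),\zeta)\di x=\min\{y,\operatorname{Im}\zeta\}$. So in the representation~\eqref{riesz} of $\tilde\Phi^j$ the Green potential is bounded in $L^1$ on every horizontal line, and the odd harmonic part is therefore locally bounded. This gives
\begin{equation}\label{lines}
\tilde\Phi^j\le Cy\quad\text{in }B_R\cap\Hp,\qquad\int_{-R}^R|\tilde\Phi^j(x,y)|\di x\le C\quad\text{for }0<y<R .
\end{equation}
By Proposition~\ref{class}(b), $\tilde\Phi^j$ and $\tilde w^j$ are harmonic near any compact subset of $\Hp$ for large $j$. Hence, along a subsequence, $\tilde\Phi^j\to\tilde\Phi$ smoothly in $\Hp$ and, by~\eqref{lines}, in $L^1_\loc(\R^2)$.

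For $0<t<R$, cover $(-R,R)\times(t,2t)$ by $O(1/t)$ discs of radius $t/4$ centered in this set. Then~\eqref{wbound}, the Cauchy--Schwarz inequality and~\eqref{lines} give
\[
\int_{(-R,R)\times(t,2t)}|\nabla\tilde w^j|\le Ct^{-1/2}\Big(\int_{(-2R,2R)\times(0,3t)}|\tilde\Phi^j|\Big)^{1/2}\le C .
\]
With $q_j:=\tilde w^j(0,1)$, it follows that $\int_{-R}^R|\tilde w^j(x,y)-q_j|\di x\le C(1+|\log y|)$. So, along a subsequence, $\tilde w^j-q_j$ converges smoothly in $\Hp$ and in $L^1(B_R\cap\Hp)$ for every $R$.

\emph{Step 3: boundary values.} This is where $(H_A)$ is used. Rescale $(\Phi^j,w^j)$ by $t_j\le R$ around $(x_j,0)$, with $|x_j|\le R$. The rescaled Airy functions vanish for $y<0$ and are at most $(A+2/j)y^+$, so they are precompact. By $(H_A)$, every limit is affine between finitely many horizontal lines. By Proposition~\ref{class}(c) and~\eqref{hopf}, the rescaled $\nabla w^j$ tend to zero off these lines. By~\eqref{wbound} they tend to zero in $L^1_\loc$. Therefore there are $o_j\to0$ such that
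\begin{equation}\label{small}
\fint_{B_t(x,0)}|\Phi^j|\le Ct,\qquad\fint_{B_t(x,0)}|w^j|\le o_j\sqrt t\qquad\text{for }|x|\le R,\ 0<t\le R .
\end{equation}

Take a Whitney partition of unity $\{\chi_i\}$ of $\Hp$. We require that $\chi_i$ is supported in a disc $B^i$ of radius $\ell_i$ centered at height $4\ell_i$, that $|D^n\chi_i|\le C\ell_i^{-n}$ for $n\le2$, and that the doubled discs $2B^i$ have bounded overlap. Let $\varphi\in C_c^\infty(\R^2)$ vanish on $\{y=0\}$. The function $\varphi\sum_{\ell_i\le t}\chi_i$ is supported in $\{y\le5t\}$ and has Laplacian $O(1/t)$ in $\Hp$. So~\eqref{small} gives
\[
\int_\Hp w^j\Delta\varphi=\lim_{t\to0}\sum_{\ell_i>t}\int w^j\Delta(\varphi\chi_i),\qquad\Big|\int w^j\Delta(\varphi\chi_i)\Big|\le Co_j\ell_i^{3/2}.
\]
A term vanishes unless $B^i$ meets both $\supp\varphi$ and $K(\Phi^j)$. For such $i$, \eqref{small} and Proposition~\ref{class}(d) give $\Delta\Phi^j(2B^i)\ge c\ell_i$. Summing over these indices, we obtain $\sum\ell_i\le C$ and, by~\eqref{moment}, $\sum\ell_i^2\le Ch_j$. Hence $\sum\ell_i^{3/2}\le C\sqrt{h_j}$, and
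\[
\int_\Hp\tilde w^j\Delta\varphi\to0 .
\]
Choosing $\varphi$ with $\int_\Hp\Delta\varphi\ne0$ shows that $q_j$ converges. Thus $\tilde w^j\to\tilde w$ in $\Hp$, and the odd extension of $\tilde w$ is harmonic in $\R^2$.

\emph{Step 4: conclusion.} We have $D^2\tilde\Phi=-Q(\nabla\tilde w)$ in $\Hp$. So $\tilde\Phi$ is smooth up to $\{y=0\}$, where $\partial_{xx}\tilde\Phi=(\partial_y\tilde w)^2\ge0$. Its trace is therefore convex, and it is nonpositive by~\eqref{lines}. Hence the trace is constant and $\partial_y\tilde w=0$ on $\{y=0\}$. It follows that $\tilde w=0$ and $\tilde\Phi=b_0+b_1y$ in $\Hp$. By homogeneity, $h_j(r)/h_j\to C_*|b_0|/r$ with $C_*$ independent of $r$. Since the ratio equals $1$ at $r=1$, it tends to $2$ at $r=\frac12$. This contradicts~\eqref{doubling}.
\end{proof}

\begin{proposition}\label{TtoH}
If $(T_{A'})$ holds for every $A'<A$, then $(H_A)$ holds.
\end{proposition}

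\begin{proof}
Let $\Phi$ be a counterexample, and let $\bar y\ge0$ be the largest number such that $\Phi$ depends only on $y$ in $\{y<\bar y\}$. There $\Phi$ is convex, with finitely many kinks. So it agrees with a nondecreasing affine function $\ell(y)$ in a strip just below $\{y=\bar y\}$. We translate so that $\bar y=0$, and let $\alpha(x)$ be the multiplicity of $\Phi-\ell$. After a horizontal translation, $\alpha(0)<\inf_\R\alpha+c_1$.

Put $\Psi:=\Phi-\ell-\alpha(0)y$ in $\Hp$. By Lemma~\ref{regular}, $\Psi=0$ in $P:=(-4t,4t)\times(0,4t)$ for some $t>0$. The subharmonic function $\Psi-Ay$ is bounded above in $\Hp$ and has nonpositive upper limits on $\{y=0\}$. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{PL}
\Psi\le Ay\qquad\text{in }\Hp .
\end{equation}
Let $K^+$ be the closure of $K(\Phi)\cap\Hp$. It suffices to show that $K^+$ misses the strip $S:=\{0<y<t\}$. Indeed, $\Psi$ then vanishes in $S$ by analytic continuation, contrary to the choice of $\bar y$.

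Suppose that $K^+$ meets $S$. Let $z_0:=(0,2t)$, and for small $\rho>0$ consider the barrier
\[
b(z):=y+\rho\log(|z-z_0|/t).
\]
It attains its minimum $s$ over $K^+$ at a point $z_*=(x_*,y_*)$, and $s<t$ if $\rho$ is small. Since $b\ge y$ outside $B_t(z_0)\subset P$, we have $y_*<t$. Hence $|x_*|\ge4t$ and $s\ge\rho\log4$. In $S$ the function $b$ increases with $y$ and with $|x|$. So $V:=S\cap\{b<s\}$ is connected, meets $P$, and misses $K^+$. Therefore $\Psi=0$ in $V$.

If $y_*=0$, then $V$ contains a small sector with vertex $z_*$, because $\partial_xb(z_*)\ne0$. The blow-up in Lemma~\ref{potential} gives $\alpha(x_*)=\alpha(0)$. Lemma~\ref{regular} then shows that $z_*\notin K^+$, a contradiction.

So $0<y_*<t$. We claim that
\begin{equation}\label{barrier}
\Psi\le A(b-s)\qquad\text{in }\Hp\cap\{b>s\}.
\end{equation}
A point of $\Hp\cap\{b=s\}$ lies in $B_t(z_0)$ or in the smooth curve $S\cap\partial V$, and in both cases $\Psi=0$ there. On $\{y=0\}$ and at infinity the required inequality follows from~\eqref{PL}. Thus~\eqref{barrier} holds by the maximum principle.

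For small $\rho$, the tangent $\tau$ to $\{b=s\}$ at $z_*$ is nearly horizontal. Since $|x_*|\ge2|y_*-2t|$, we find
\[
D^2b(z_*)\tau\cdot\tau=\rho\,\frac{|z_*-z_0|^2-2(\tau\cdot(z_*-z_0))^2}{|z_*-z_0|^4}<0,\qquad
|\nabla b(z_*)|^2=1+\frac{2\rho(y_*-2t)+\rho^2}{|z_*-z_0|^2}<1 .
\]
Take orthonormal coordinates $(x',y')$ centered at $z_*$, with the $y'$-axis along $\nabla b(z_*)$. By the first inequality, $\Psi$ vanishes near $z_*$ in a set $\{y'<cx'^2\}$ with $c>0$. By the second one and~\eqref{barrier}, its multiplicity at $z_*$ is less than $A$. The hypothesis gives $z_*\notin K(\Phi)$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
The supremum of the numbers $A$ for which $(T_A)$ holds is at least $c_0$. By Propositions~\ref{TtoH} and~\ref{HtoT} it cannot be finite. So $(T_A)$ and $(H_A)$ hold for every $A$, and (1) follows. In (2), comparison with harmonic functions in large half-discs gives $\Phi\le Ay^+$ for some $A$, and $(H_A)$ applies.
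\end{proof}

\section{From diffuse to sharp cracks}\label{limit}

We first need a counterpart of Theorem~\ref{rigid} at scale $\eps$. It is related to the half-space theorems for the Allen--Cahn equation in~\cite{HLSWW}, but here the elastic field is known to vanish only on one side.

\begin{lemma}\label{profile}
Let $(u_k,v_k)$ be critical points with $\eps_k=1$ and $\eta_k,\lambda_k\to0$, in discs exhausting $\R^2$. Assume that $v_k\to v\not\equiv1$ locally uniformly, and that:
\begin{enumerate}
\item for every $\delta>0$ there is $L_\delta$ such that $v>0$ in $\{y<-\delta|x|-L_\delta\}$;
\item $\int_J a_k|\nabla u_k|^2(0,y)\di y\to0$ for some nontrivial interval $J\subset(-\infty,-L_1)$.
\end{enumerate}
Then $v=1-e^{-|y-y_0|/2}$ for some $y_0$, and $v_k\to v$ in $C^1_\loc(\{y\ne y_0\})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{pointwise}, $\nabla u_k$ is locally bounded in $\{v>0\}$, so $v_k\to v$ smoothly there. Let $O$ be the component of $\{v>0\}$ containing the sets in (1), and let $Z:=\R^2\setminus O$. Up to constants and a subsequence, $u_k\to u$ smoothly in $O$. The pair $(u,v)$ solves~\eqref{EL} with $\eta=0$ in $O$, and is analytic there. By (2), $\nabla u=0$ on a segment. By uniqueness for the Cauchy problem $u$ is constant in $O$, say $u=0$.

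Set $\phi:=v$ in $O$ and $\phi:=-v$ in $Z$. We claim that
\begin{equation}\label{super}
\phi-4\Delta\phi\ge1_O-1_Z\qquad\text{in }\mathcal D'(\R^2).
\end{equation}
Equality holds in $O$. In the interior of $Z$ the inequality follows from $\Delta v\ge-p/4$. Since $\phi=0$ on $\partial O$, it remains to prove that $\Delta\phi\le\frac14$ in $\R^2$.

Let $\mathsf d_k(z)$ be the distance from $(v_k(z),u_k(z))$ to $(2,0)$ in the metric~\eqref{metric}. Distance functions of this metric are convex, so~\eqref{chain} gives $\Delta\mathsf d_k\ge-\frac14$. Paths along coordinate lines give
\[
2-v_k\le\mathsf d_k\le\min\big\{2-v_k+\sqrt2\,|u_k|,\ 2+v_k+\sqrt{\eta_k}\,|u_k|\big\}.
\]
The functions $\mathsf d_k$ are equi-Lipschitz by Lemma~\ref{pointwise}, and $\sqrt{\eta_k}\,u_k\to0$ because $\lambda_k\to0$. So a subsequence of $2-\mathsf d_k$ converges to a function $\psi$ with $\Delta\psi\le\frac14$, $\psi\ge\phi$ in $\R^2$, and $\psi=\phi$ in $\overline O$. A smooth function touching $\phi$ from below on $\partial O$ therefore touches $\psi$ from below. Hence $\Delta\phi\le\frac14$ in $\R^2$ in the viscosity sense, and so in distributions. This proves~\eqref{super}.

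Let $\Gamma$ be the kernel of $(1-4\Delta)^{-1}$. It is radial and positive, has integral one, and satisfies $\Gamma(z)\le Ce^{-|z|/2}$ for $|z|\ge1$. By~\eqref{super}, $\phi\ge1-2\,\Gamma*1_Z$. So $Z\ne\emptyset$, because $v\not\equiv1$, and
\begin{equation}\label{nonlocal}
\Gamma*1_Z\ge\tfrac12\qquad\text{on }Z .
\end{equation}
Let $f(x):=|x|+\sqrt{|x|}$ and $0<\delta\le1$. By (1), $y+\delta f(x)$ attains its minimum over $Z$ at some $(x_\delta,y_\delta)$. Applying~\eqref{nonlocal} at this point gives
\[
0\le\int_\R\int_0^{\delta(f(x_\delta+t)-f(x_\delta))}\Gamma(t,s)\di s\di t .
\]
Suppose that $|x_\delta|$ is large. For $0<t<|x_\delta|$, the contributions of $t$ and $-t$ have a negative sum, by concavity of $f$ on half-lines. Those with $1<t<2$ add up to at most $-c\delta|x_\delta|^{-3/2}$. The range $|t|>|x_\delta|$ contributes at most $C\delta e^{-|x_\delta|/4}$. Hence $x_\delta$ is bounded independently of $\delta$.

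Letting $\delta\to0$, we see that $y$ attains a minimum $y_0$ on $Z$. By~\eqref{nonlocal} at a minimum point, the closed set $Z$ is the whole half-plane $\{y\ge y_0\}$. The function $g:=\operatorname{sgn}(y_0-y)(1-e^{-|y-y_0|/2})$ satisfies~\eqref{super} with equality. So $\phi-g$ is a nonnegative supersolution for $1-4\Delta$. It vanishes in $O$, by uniqueness of bounded solutions of the Dirichlet problem. The strong maximum principle gives $\phi=g$.
\end{proof}

We now treat a straight limit crack. For a critical point, set
\[
\xi:=\eps(\partial_xv)^2+\Big|\eps(\partial_yv)^2-\frac{p^2}{4\eps}\Big|,\qquad\gamma:=(m-\xi)^+ .
\]
For the profile of Lemma~\ref{profile} we have $\xi=0$ and $\int_\R\gamma\di y=1$.

\begin{proposition}\label{flat}
Let $I$ be a bounded open interval. Consider an admissible sequence in $I\times(-1,1)$ with locally bounded energy, such that $\Phi_k\to\theta y^+$ in $L^1_\loc$ with $\theta>0$. Then $\theta$ is an integer, and
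\begin{equation}\label{most}
\Big(\theta-\int_{-1/2}^{1/2}\gamma_k(\cdot,y)\di y\Big)^+\to0\qquad\text{in measure on }I .
\end{equation}
\end{proposition}

\begin{proof}
Necessarily $\theta\ge c_0$. By induction on $\lfloor\theta/c_0\rfloor$, we may assume the proposition for all multiplicities not exceeding $\theta-c_0$. Suppose it fails for our sequence. We replace $I$ by a compactly contained subinterval and pass to a subsequence. Then there are $b>0$ and sets $S_k\subset I$ with $|S_k|\ge b$ such that
\begin{equation}\label{bad}
\text{either }\theta\notin\N,\quad\text{or }\int_{-1/2}^{1/2}\gamma_k(x,y)\di y\le\theta-b\ \text{ for all }x\in S_k .
\end{equation}

\emph{Step 1: choice of a vertical line.} By Proposition~\ref{class}(a), there are constants $c_k^\pm$ with $u_k-c_k^\pm\to0$ in $H^1_\loc(\{\pm y>0\})$. With the energy bound, this gives $a_k\nabla u_k\to0$ in $L^1_\loc$ across $\{y=0\}$ as well. We test the equation for $u_k$ with a cut-off function times the truncation of $u_k-c_k^\pm$ at the levels $\pm M$. For every fixed $M$ we obtain
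\[
\int_{I\times(-1/2,1/2)}1_{Y_k}\,a_k|\nabla u_k|^2\to0,\qquad Y_k:=\{|u_k-c_k^+|<M\}\cup\{|u_k-c_k^-|<M\}.
\]
Next we use~\eqref{pint}, the weak type maximal inequality, and the trace theorem on $\{y=\pm\frac12\}$. After removing from $S_k$ a set of measure at most $b/2$, the sets $S_k$ stay away from the ends of $I$, and there is $\Lambda$, independent of $M$, such that the following holds uniformly for $x\in S_k$:
\begin{gather}
\int_{J\times(-1/2,1/2)}\frac{p_k}{\eps_k}\le\Lambda|J|\quad\text{for every interval }J\subset I\text{ with }x\in\overline J;\label{max}\\
u_k(x,\pm\tfrac12)-c_k^\pm\to0,\qquad\nabla\Phi_k(x,\tfrac12)\to(0,\theta),\qquad\nabla\Phi_k(x,-\tfrac12)\to0;\label{ends}\\
\int_{-1/2}^{1/2}\big(1_{Y_k}a_k|\nabla u_k|^2\big)(x,y)\di y\to0 .\label{outer}
\end{gather}
Let $c:=b/(5|I|)$. The union of the open intervals $J\subset I$ with $|S_k\cap J|<c|J|$ meets $S_k$ in measure at most $2c|I|<b/2$. So we can choose $x_k\in S_k$ such that
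\begin{equation}\label{dense}
|S_k\cap J|\ge c|J|\qquad\text{for every interval }J\subset I\text{ with }x_k\in\overline J .
\end{equation}

\emph{Step 2: the outer parts of the line.} Call a subsegment of $\{x_k\}\times[-\frac12,\frac12]$ \emph{outer} if it contains one of the two ends and $v_k\ge\frac12$ on it. By~\eqref{max} and~\eqref{pw}, $u_k$ oscillates by at most $C\sqrt\Lambda$ on an outer segment. We fix $M:=1+C\sqrt\Lambda$ in Step~1. Then outer segments $\sigma$ lie in $Y_k$, and
\begin{equation}\label{drift}
\int_\sigma a_k|\nabla u_k|^2\di y=o(1),\qquad\int_\sigma|D^2\Phi_k|\di y\le o(1)+C\Lambda\max_\sigma p_k .
\end{equation}
Fix $s\in(0,\frac12]$ with $C\Lambda s<\theta$, and let $D_k:=\{p_k\ge s\}$. By~\eqref{ends} and~\eqref{drift}, the line contains a point $z_k=(x_k,y_k)\in D_k$, and $y_k\to0$. For a fixed small $r_0$ and $0<\delta\le1$, define
\[
r_k(\delta):=\max\big\{|z-z_k|:\ z\in D_k\cap\overline B_{r_0}(z_k),\ |y-y_k|\ge\delta|x-x_k|\big\}.
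\]
This is nonincreasing in $\delta$. It tends to zero as $k\to\infty$, because $D_k$ converges to $\{y=0\}$.

Let $t_k\ge4r_k(1)$ with $t_k/\eps_k\to\infty$. If $t_k\le|y-y_k|\le r_0/2$, the disc of radius $|y-y_k|/4$ around $(x_k,y)$ misses $D_k$. By~\eqref{max}, its energy is at most $C\Lambda$ times its radius. Rescaling these discs and applying Proposition~\ref{class}(e) and (a), we see that $p_k(x_k,y)\to0$ uniformly for such $y$. For $|y-y_k|\ge r_0/2$ this is clear. So~\eqref{drift} yields, uniformly for $|y|\le\frac12$,
\begin{equation}\label{force}
\nabla\Phi_k(x_k,y)\to(0,\theta)\ \text{ for }y\ge y_k+t_k,\qquad\nabla\Phi_k(x_k,y)\to0\ \text{ for }y\le y_k-t_k .
\end{equation}
After passing to a subsequence, either $r_k(\delta)/\eps_k$ is bounded for every $\delta$, or it tends to infinity for all small $\delta$. We treat these cases in turn.

\emph{Step 3: the crack is flat down to scale $\eps_k$.} In the first case, rescale by $\eps_k$ around $z_k$. By Lemma~\ref{pointwise}, $v_k$ and $\nabla\Phi_k$ are equi-Lipschitz. By~\eqref{max} and~\eqref{ends}, $\nabla\Phi_k$ is uniformly bounded on $\{x=0\}$. So along a subsequence they converge locally uniformly to $v$ and $\nabla\Phi$, with $v(0)\le1-s$. Lemma~\ref{profile} applies: (1) holds because $r_k(\delta)/\eps_k$ is bounded, and (2) follows from~\eqref{drift}. Hence $v=1-e^{-|y-y_0|/2}$.

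The function $\partial_y\Phi-\frac12\int_{-\infty}^ye^{-|t-y_0|}\di t$ is harmonic and Lipschitz, hence affine. It is bounded on $\{x=0\}$, hence constant there. So $\partial_y\Phi(0,\cdot)$ increases by exactly $1$ from $-\infty$ to $+\infty$. Since $t_k/\eps_k$ may diverge arbitrarily slowly in~\eqref{force}, this increase equals $\theta$. Thus $\theta=1$. Moreover $\liminf_k\int_{-1/2}^{1/2}\gamma_k(x_k,y)\di y\ge1$ by Fatou's lemma. This contradicts~\eqref{bad}.

\emph{Step 4: the crack splits.} In the second case, fix a small $\delta$ and rescale by $r_k(\delta)$ around $z_k$. We obtain an admissible sequence in $\R^2$, with locally bounded energy by~\eqref{max}. By~\eqref{force} and the trace inequality, its Airy functions converge, up to constants and a subsequence, to some $\Phi^\delta\in\CC(\R^2)$. By Proposition~\ref{class}(e), $K^\delta:=K(\Phi^\delta)$ is contained in $\overline B_1\cup\{|y|\le\delta|x|\}$. It contains $0$ and a point with $y\ne0$.

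By~\eqref{force} and the $W^{2,1}$ convergence off $K^\delta$, we have $\nabla\Phi^\delta(0,y)=(0,\theta)$ for $y>4$ and $\nabla\Phi^\delta(0,y)=0$ for $y<-4$. By analytic continuation these values persist in the corresponding components of $\R^2\setminus K^\delta$. In particular, every vertical line meets $K^\delta$. Put
\[
g^+(x):=\max\{y:(x,y)\in K^\delta\},\qquad g^-(x):=\min\{y:(x,y)\in K^\delta\}.
\]
The function $g^+$ is upper semicontinuous, and $\Phi^\delta$ is affine above its graph. If $g^+$ were not convex, a strictly concave parabola would touch it locally from above, contradicting Theorem~\ref{rigid}(1). So $g^+$ is convex, and likewise $g^-$ is concave. By their growth, both are $\delta$-Lipschitz.

The convex function $d:=g^+-g^-\ge0$ is not identically zero. Otherwise $K^\delta$ would be a line on which affine functions with gradients $(0,\theta)$ and $0$ agree. It would then be horizontal, which it is not. Hence $d$ is bounded below by a positive constant on a half-line, say on $[l_1,\infty)$ with $l_1>0$.

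Set $l_{i+1}:=l_i+d(l_i)$ and take $n\ge2$ with $l_n\ge2l_1/c$. By~\eqref{dense}, the rescaled sets $S_k$ satisfy $|S_k\cap[l_1,l_n]|\ge cl_n/2$. So, along a subsequence, they fill a fraction at least $c/2$ of one fixed interval $[l_i,l_{i+1}]$. We rescale once more, by $d(l_i)$ around $(l_i,g^-(l_i))$, and keep the notation. Now
\[
g^-(0)=0,\qquad g^+(0)=1,\qquad|S_k\cap[0,1]|\ge c/2 .
\]
Applying~\eqref{max} at a point of $S_k\cap[0,1]$ gives $\limsup_kE_k(B_R)\le C\Lambda R$ for $R\ge1$. We normalize $\Phi^\delta=0$ below the graph of $g^-$. Then Poincar\'e's inequality gives $\fint_{B_R}|\Phi^\delta|\le C\Lambda R$ for $R\ge1$. All these constants are independent of $\delta$.

Let $\delta\to0$ along a sequence for which $\Phi^\delta\to\Phi\in\CC(\R^2)$. The limit vanishes for $y<0$, has gradient $(0,\theta)$ for $y>1$, and is at most $C(1+|z|)$. By Proposition~\ref{class}(c), its crack contains $(0,0)$ and $(0,1)$. Theorem~\ref{rigid}(2) gives
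\[
\Phi=\sum_{i}\theta_i(y-y_i)^+,\qquad\sum_i\theta_i=\theta,
\]
with at least two terms. Hence $c_0\le\theta_i\le\theta-c_0$.

For each $\delta$ choose one sufficiently large $k$. This diagonal sequence is admissible, has locally bounded energy, and converges to $\Phi$. The induction hypothesis applies, after a dilation, in disjoint thin rectangles around the segments $(0,1)\times\{y_i\}$. So each $\theta_i$ is an integer, and $\theta\in\N$. Adding the estimates~\eqref{most}, we also find that the vertical integral of $\gamma_k$ exceeds $\theta-b$ on $[0,1]$, outside a set whose measure tends to zero. Since $|S_k\cap[0,1]|\ge c/2$, this contradicts~\eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The sequence is admissible in every disc $B\Subset\Om$, since $\lambda_k\le2\sqrt{\eta_k/\eps_k}\,\|u_k\|_\infty$. We pass to a subsequence along which $u_k\rightharpoonup u$ weakly$^*$ in $L^\infty$ and
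\[
a_k|\nabla u_k|^2+\mu_k,\qquad m_k,\qquad\big|\eps_k|\nabla v_k|^2-p_k^2/(4\eps_k)\big|,\qquad2\eps_k\nabla v_k\otimes\nabla v_k
\]
converge to measures $E$, $m$, $\varrho$ and $\mathsf M$. By~\eqref{pw}, $\varrho+|\mathsf M|\le Cm$. Let $K:=\supp m$. In $B$, the normalized Airy functions are bounded in $W^{2,1}$. A subsequence converges to some $\Phi\in\CC(B)$ with $\nabla\Phi\in BV$ and $\Delta\Phi=m$.

By Proposition~\ref{class}(b) and Poincar\'e's inequality, $|D^2\Phi|(B_r(z))\ge cr$ for $z\in K\cap B$ and small $r$. Hence $\HH^1\res K\le C|D^2\Phi|$ in $B$ \cite[Theorem~2.56]{AFP}. The diffuse part of $D^2\Phi$ vanishes on sets of finite length \cite[Proposition~3.92]{AFP}, and $\Phi$ is smooth outside $K$. So $K\cap B$ agrees with the jump set of $\nabla\Phi$ up to an $\HH^1$-null set. In particular $K$ is rectifiable.

Proposition~\ref{class}(a) and (e) now give statement (1), and show that $u$ is harmonic outside $K$. Since $K$ has zero area, $a_k\nabla u_k\rightharpoonup\nabla u$ in $L^2(\Om)$, so $\dive\nabla u=0$. The jump part of $D^2\Phi$ is symmetric and has nonnegative trace. Therefore
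\begin{equation}\label{hess}
D^2\Phi=Q(\nabla u)\di z+\theta\,\nu\otimes\nu\,\HH^1\res K,\qquad m=\theta\,\HH^1\res K,
\end{equation}
with $\theta>0$. Passing to the limit in $\dive(m_kI-D^2\Phi_k)=0$ gives~\eqref{inner}.

For $\HH^1$-a.e.\ $z_0\in K$, the point $z_0$ is a jump point of $\nabla\Phi$ with jump $\theta(z_0)\nu(z_0)$, the ratio $E(B_r(z_0))/r$ stays bounded as $r\to0$, and $z_0$ is a Lebesgue point of $\mathrm d\varrho/\mathrm dm$ and $\mathrm d\mathsf M/\mathrm dm$ with respect to $m$. Rotate so that $\nu(z_0)=(0,1)$. Rescaling around $z_0$ and taking a diagonal sequence, we obtain a sequence as in Proposition~\ref{flat}, with multiplicity $\theta(z_0)$. We can arrange that its limit measures $\varrho$ and $\mathsf M$ have constant densities with respect to $m$, equal to the original densities at $z_0$.

Thus $\theta(z_0)$ is an integer. On a rectangle $R=J\times(-\frac12,\frac12)$ with $J\Subset I$, \eqref{most} gives
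\[
\liminf_k\int_R\gamma_k\ge\theta(z_0)|J|=\lim_k\int_Rm_k .
\]
So $\min\{m_k,\xi_k\}=m_k-\gamma_k\to0$ in $L^1(R)$. Since $\xi_k\le Cm_k$, also $\xi_k\to0$ in $L^1(R)$. This shows that $\mathrm d\varrho/\mathrm dm=0$ and $\mathrm d\mathsf M/\mathrm dm=\nu\otimes\nu$ at $z_0$.

We have proved (2) and the first two limits in (3). The third follows from them, \eqref{airy} and~\eqref{hess}. Finally, $\HH^1(K)\le m(\Om)<\infty$, so $u\in SBV(\Om)$ by \cite[Proposition~4.4]{AFP}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{griffith}]
Since $\dive\nabla u=0$, the normal derivative has no jump on $\Sigma$. Integration by parts in~\eqref{inner} gives $\partial_\tau(\theta\tau)=[Q(\nabla u)]\nu$ in distributions on $\Sigma$, that is,
\[
\partial_\tau\theta=2\,\partial_\nu u\;\partial_\tau[u],\qquad\theta\kappa=-[|\nabla u|^2].
\]
So $\theta$ is continuous. Being integer valued, it is constant, and~\eqref{laws} follows. Where $\partial_\nu u\ne0$ we get $[\nabla u]=0$, and hence $\kappa=0$. To obtain~\eqref{Jint}, test~\eqref{inner} with a constant vector times radial cut-offs that approach $1_{B_r(z_0)}$.
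\end{proof}

\section{Examples}\label{examples}

\subsection*{First Example}
The multiplicity cannot be removed from Theorem~\ref{main}. We show this by the local minimization method of Kohn and Sternberg~\cite{KS}.

\begin{proposition}\label{example}
For every integer $n\ge1$ there is a sequence as in Theorem~\ref{main} in $\Om=(-1,1)^2$ with $K=\Om\cap\{y=0\}$ and $\theta=n$.
\end{proposition}

\begin{proof}
Fix distinct $y_1,\dots,y_n\in(-1,1)$ and let $u_0:=\sum_i1_{\{y>y_i\}}$. Take $\eta=\eps^2$, and let $(\bar u_\eps,\bar v_\eps)(y)$ be a one-dimensional recovery sequence for $u_0$, with values in $[0,n]\times[0,1]$. In $\Om':=(-2,1)\times(-1,1)$, minimize $\J_\eps$ among the pairs that equal $(\bar u_\eps,\bar v_\eps)$ for $x<-1$ and satisfy $\|u-u_0\|_{L^2}\le\rho$. By truncation, there are minimizers with values in $[0,n]\times[0,1]$. By~\cite{AT}, a subsequence of the displacements converges in $L^2$ to some $u\in SBV(\Om')$ with $\G(u)\le3n$. We claim that $u=u_0$ if $\rho$ is small.

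By compactness in $SBV(-1,1)$, there is $\delta>0$ such that $\int|f'|^2+\#J_f\ge n$ whenever $\|f-u_0\|_{L^2(-1,1)}\le\delta$. Let $X$ be the set of $x$ with $\|u(x,\cdot)-u_0\|_{L^2}>\delta$, so that $|X|\le\rho^2/\delta^2$. Vertical slicing gives $\int(\partial_yu)^2+\int_{J_u}|\nu_y|\ge n(3-|X|)$. Hence
\[
\int_{\Om'}(\partial_xu)^2+\frac12\int_{J_u}\nu_x^2\di\HH^1\le n|X|,\qquad\text{and so}\qquad|D_xu|(\Om')\le C\sqrt{|X|}.
\]
Since $u=u_0$ for $x<-1$, we get $\|u(x,\cdot)-u_0\|^2_{L^2}\le C\rho/\delta$ for a.e.\ $x$. For small $\rho$ this forces $|X|=0$. Then $D_xu=0$ and $u=u_0$.

The $L^2$ constraint is therefore inactive for small $\eps$, and the minimizers are critical points in $\Om$. Their energy in $\Om$ is at most $2n+o(1)$. By Theorem~\ref{main}, their phase-field energies converge to $\HH^1\res J_{u_0}$. Let all $y_i$ tend to $0$ and take a diagonal sequence.
\end{proof}

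\subsection*{Second Example}
The equation for $v$ cannot be replaced by the inequality that comes from a pointwise irreversibility constraint. In $\Om=(-1,1)^2$, fix $s\in(0,1)$ and set
\[
u_\eps:=0,\qquad v_\eps:=1-s\,\frac{\cosh\big((1-|y|)/(2\eps)\big)}{\cosh\big(1/(2\eps)\big)} .
\]
The function $p=1-v_\eps$ satisfies $-\eps\Delta p+p/(4\eps)\ge0$, with zero normal derivative on $\partial\Om$. So $v_\eps$ minimizes $\J_\eps(0,\cdot)$ among the functions $v\le v_\eps$, and the pair is stable in the sense of~\cite{AB}. Its phase-field energy converges to $s^2\,\HH^1\res\{y=0\}$.

\appendix
\section{Proofs of the auxiliary lemmas}

An analogy between~\eqref{EL} and harmonic maps is used in~\cite{BMR} to prove regularity at fixed $\eps$. Here we use the sign of the curvature of the target. The plane with the metric
\begin{equation}\label{metric}
\mathrm dv^2+(\eta+v^2)\,\mathrm du^2
\end{equation}
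is complete and simply connected, with curvature $-\eta/(\eta+v^2)^2<0$. For $\eps=1$, \eqref{EL} says that the map $F:=(v,u)$ has tension field $\operatorname{grad}W$, where $W:=(1-v)^2/8$. Along $F$ we have $|\operatorname{grad}W|=p/4\le\frac14$. For a function $f$ that is smooth near the image of $F$,
\begin{equation}\label{chain}
\Delta(f\circ F)=\sum_{i=1}^2\operatorname{Hess}f(\partial_iF,\partial_iF)+\langle\operatorname{grad}f,\operatorname{grad}W\rangle .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{pointwise}]
We may assume $\eps=1$ and $z=0$. Put $e:=|\nabla v|^2+a|\nabla u|^2$. Let $\mathsf d$ be the distance from $(0,u(0))$ in the metric~\eqref{metric}. Then $\mathsf d\circ F\le1+\lambda\le2$, and the Hessian of $\mathsf d^2$ is at least twice the metric. By~\eqref{chain}, $\Delta(\mathsf d^2\circ F)\ge2e-1$. Hence $\int_{B_6}e\le C$.

Bochner's formula for nonpositively curved targets~\cite{ES} gives $\frac12\Delta e\ge\sum_i\operatorname{Hess}W(\partial_iF,\partial_iF)$. Subtracting~\eqref{chain} with $f=W$, we obtain $\Delta(\frac12e-W\circ F)\ge-\frac1{16}$. The mean value inequality gives $e\le C$ in $B_4$. This proves the lemma if $p(0)\ge\frac14$.

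Otherwise $v\ge\frac12$ in $B_\rho$ for a universal $\rho\in(0,1)$. Since $-\Delta p+p/4=v|\nabla u|^2\ge0$ and $p\ge0$, the mean value inequality for this operator gives $\int_{B_2}p\le Cp(0)$. Testing the equation then gives $\int_{B_1}v|\nabla u|^2\le Cp(0)$. In $B_\rho$ the coefficient $a$ is Lipschitz and bounded below, with universal constants. Hence $|\nabla u|^2\le Cp(0)$ in $B_{\rho/2}$. The interior gradient estimate for the equation of $p$ finally yields $|\nabla p(0)|\le Cp(0)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{potential}]
The Laplacian of $\Phi(z)-\Phi(\bar z)$ is the odd extension of $\Delta\Phi\res\Hp$. This gives~\eqref{riesz}, and hence $\alpha(0)<\infty$. If $\alpha(0)<0$, then $\Phi\le0$ near $0$. The strong maximum principle would give $\Phi=0$ near $0$, a contradiction.

Let $P(\zeta):=\operatorname{Im}\zeta/(\pi|\zeta|^2)$, which is the limit of $G(z,\zeta)/y$ as $z\to0$. By Fatou's lemma, $\alpha(0)\le\partial_yf(0)-\int_{B_\rho\cap\Hp}P\di\Delta\Phi$. The Fourier expansion of $G$ gives
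\[
\frac2{\pi r}\int_0^\pi\Phi(re^{i\vartheta})\sin\vartheta\di\vartheta=\partial_yf(0)-\int_{B_\rho\cap\Hp}P(\zeta)\min\Big\{1,\frac{|\zeta|^2}{r^2}\Big\}\di\Delta\Phi(\zeta)\ge\alpha(0).
\]
Integration in $r$ yields~\eqref{carleman}. The rescalings of $\Phi$ are precompact in $L^1_\loc$. Every limit vanishes for $y<0$, is at most $\alpha(0)y^+$, and satisfies~\eqref{carleman} for all $r$. So it equals $\alpha(0)y^+$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S.~Almi and S.~Belz, \emph{Consistent finite-dimensional approximation of phase-field models of fracture}, Ann. Mat. Pura Appl. \textbf{198} (2019); arXiv:1707.00578.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AT} L.~Ambrosio and V.~M. Tortorelli, \emph{On the approximation of free discontinuity problems}, Boll. Un. Mat. Ital. B (7) \textbf{6} (1992), 105--123.

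\bibitem{BMR1} J.-F. Babadjian, V.~Millot, and R.~Rodiac, \emph{A note on the one-dimensional critical points of the Ambrosio--Tortorelli functional}, Asymptot. Anal. \textbf{135} (2023).

\bibitem{BMR} J.-F. Babadjian, V.~Millot, and R.~Rodiac, \emph{On the convergence of critical points of the Ambrosio--Tortorelli functional}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{41} (2024), 1367--1417.

\bibitem{BRR} J.-F. Babadjian, M.~Rakovsky, and R.~Rodiac, \emph{Critical points of the two-dimensional Ambrosio--Tortorelli functional with convergence of the phase-field energy}, arXiv:2601.10875 (2026).

\bibitem{Be} F.~Bethuel, \emph{Asymptotics for two-dimensional vectorial Allen--Cahn systems}, Acta Math. (2025); arXiv:2003.10189.

\bibitem{B} B.~Bourdin, \emph{Numerical implementation of the variational formulation for quasi-static brittle fracture}, Interfaces Free Bound. \textbf{9} (2007), 411--430.

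\bibitem{BFM} B.~Bourdin, G.~A. Francfort, and J.-J. Marigo, \emph{Numerical experiments in revisited brittle fracture}, J. Mech. Phys. Solids \textbf{48} (2000), 797--826.

\bibitem{ES} J.~Eells and J.~H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964), 109--160.

\bibitem{FLS} G.~A. Francfort, N.~Q. Le, and S.~Serfaty, \emph{Critical points of Ambrosio--Tortorelli converge to critical points of Mumford--Shah in the one-dimensional Dirichlet case}, ESAIM Control Optim. Calc. Var. \textbf{15} (2009), 576--598.

\bibitem{G} A.~Giacomini, \emph{Ambrosio--Tortorelli approximation of quasi-static evolution of brittle fractures}, Calc. Var. Partial Differential Equations \textbf{22} (2005), 129--172.

\bibitem{HLSWW} F.~Hamel, Y.~Liu, P.~Sicbaldi, K.~Wang, and J.~Wei, \emph{Half-space theorems for the Allen--Cahn equation and related problems}, J. Reine Angew. Math. \textbf{770} (2021), 113--133.

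\bibitem{H} L.~H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{HT} J.~E. Hutchinson and Y.~Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 49--84.

\bibitem{KN} D.~Knees and M.~Negri, \emph{Convergence of alternate minimization schemes for phase-field fracture and damage}, Math. Models Methods Appl. Sci. \textbf{27} (2017), 1743--1794.

\bibitem{KS} R.~V. Kohn and P.~Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{111} (1989), 69--84.

\bibitem{Le} N.~Q. Le, \emph{Convergence results for critical points of the one-dimensional Ambrosio--Tortorelli functional with fidelity term}, Adv. Differential Equations \textbf{15} (2010), 255--282.

\bibitem{L} J.-C. L\'eger, \emph{Flatness and finiteness in the Mumford--Shah problem}, J. Math. Pures Appl. \textbf{78} (1999), 431--459.

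\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. \textbf{149} (1999), 785--829.

\bibitem{R} M.~Rakovsky, \emph{Critical points of the one dimensional Ambrosio--Tortorelli functional with an obstacle condition}, arXiv:2411.02260 (2024).

\bibitem{Ra} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\end{thebibliography}

\end{document}
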